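\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The height exponent of random heaps\\ and of directed animals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Directed animals in the plane are heaps of dimers. They were counted exactly in the 1980s and their width is known, but their height has been accessible only to numerical methods. We prove that there is an exponent $\nu$, strictly between $1/2$ and $1$, such that a uniform directed animal with $n$ sites has height $n^{\nu+o(1)}$. The exponent is the same on the square and triangular lattices, and for heaps of segments of any fixed length. It also governs the parallelism of a large concurrent system: under the uniform measure on infinite traces, a line of $n$ actions has speedup $n^{2-2\nu+o(1)}$. The proof describes the order of a large heap by a flow of skew Brownian motions of parameter $1/3$, and identifies $\nu$ as the growth exponent of the longest chain in this continuous order.
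\end{abstract}

\section{Introduction}

A trace monoid describes the executions of a concurrent system. Its letters are actions, and independent actions commute. Following Viennot~\cite{Vi}, a trace can be drawn as a heap of pieces. The number of pieces is the time needed to execute the trace sequentially, and the number of layers, called the height, is the time needed in parallel.

Abbes and Mairesse~\cite{AM} constructed the uniform measure on infinite traces and applied it to the \emph{speedup}, the ratio of these two times for a typical long trace. They expressed it as the stationary mean size of a layer in an explicit Markov chain. This gives the speedup of any one small system. It does not show how parallelism grows with the size of the system, because the chain has exponentially many states and its stationary law is not explicit.

\medskip
\noindent\textbf{A line of actions.}
Take letters $1,\dots,n$, and let $i$ and $j$ commute unless $|i-j|\le1$. The traces are heaps of dimers on a segment. If the letters are drawn independently and uniformly, a first moment bound on the number of chains shows that the speedup has order $n$. Suppose instead that all \emph{traces} of a given length are equally likely. Is the speedup then bounded, linear in $n$, or in between?

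This is a finite-size form of an old problem in statistical physics. Heaps of dimers with a single bottom piece are in bijection with directed animals in the plane. These were counted by Dhar~\cite{Dh} and by Gouyou-Beauchamps and Viennot~\cite{GV}, and an animal with $n$ sites has width of order $n^{1/2}$. Its extent in the preferred direction is expected to be $n^{\nu_\parallel}$ for some exponent $\nu_\parallel$. Nadal, Derrida and Vannimenus~\cite{NDV} suggested $\nu_\parallel=9/11$ in 1982, from computations on strips. The series analysis of Conway and Guttmann~\cite{CG} later gave $\nu_\parallel\approx0.8172$. To our knowledge, the existence of this exponent had not been proved, nor had either of the easy bounds $n^{1/2}$ and $n$ been improved by a power of $n$.

\medskip
\noindent\textbf{Results.}
We prove that the exponent exists, that it lies strictly between $1/2$ and $1$, and that it does not depend on the length of the pieces. Writing $\nu$ for its value, a uniform directed animal has height $n^{\nu+o(1)}$ with overwhelming probability, and the speedup of the line is $n^{2-2\nu+o(1)}$. So the parallelism of a uniform execution is polynomially unbounded, and also polynomially smaller than the system allows.

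A heap is coded by a random walk. The pieces that lie above a given piece are delimited by a \emph{front}, which the walk pushes down each time it crosses the front from below. The distance from the walk to the front converges to a skew Brownian motion, with parameter $1/3$ for every length of the pieces. This defines a continuous random order. We then show that multiplying the size of a heap by $N$ multiplies its mean height by the mean length of the longest chain among $N$ points of the continuous order, up to a power of $\log N$. This gives both existence and universality. The two strict inequalities come from local modifications that lose, or gain, a constant factor at every scale.

We characterize $\nu$ through the continuous order, but we do not compute it. The bounds that our proofs give are far from the numerical value.

\medskip
\noindent\textbf{Related work.}
The speedup for uniform traces was studied by Krob, Mairesse and Michos~\cite{KMM} through generating series. The correspondence between animals and heaps is due to Viennot; see \cite{BP,BR}. The coding of heaps of dimers by paths is classical, and appears for instance in \cite{VNB}. H\'enard, Maurel-Segala and Singh~\cite{HMS} used a random walk coding to construct the local limit of directed animals.

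Skew Brownian motions driven by a common noise were studied by Burdzy and Chen~\cite{BC}. The idea of describing a random order by such a flow comes from the work of Borga on random permutations~\cite{Bo}. Longest chains in other orders built from Brownian motion have been studied recently. For Brownian separable permutons, power bounds were proved in \cite{BDG} and the exponent was found in \cite{ABBDS}. Borga and Gwynne~\cite{BG} found the exponent for bipolar-oriented triangulations. If our front did not move, chains would be increasing subsequences of a random walk, whose exponent is $1/2$~\cite{ABP}. None of these results covers heaps, and we do not use them. The configurations by which we join two chains play the role of the ``hat lemma'' of \cite{AM}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{s:results} states the theorems. Section~\ref{s:examples} gives an example and the application to directed animals. Section~\ref{s:tools} introduces fronts and their scaling limit. Section~\ref{s:proofs} contains the proofs of the theorems, and Section~\ref{s:conclusion} lists some open problems.

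\section{Framework and results}\label{s:results}

\subsection{Heaps of segments}

Fix an integer $r\ge1$. Let $\M^{(r)}$ be the trace monoid with alphabet $\ZZ$ in which distinct letters $i$ and $j$ commute if and only if $|i-j|>r$. The letter $i$ may be pictured as a segment covering the sites $i,\dots,i+r$, so that $r=1$ gives dimers. Let $\M^{(r)}_n$ be the submonoid generated by $1,\dots,n$.

The indices $k$ of a word $x_1\cdots x_L$ are its \emph{pieces}, and $x_k$ is the \emph{column} of the piece $k$. Two pieces are \emph{dependent} if their columns differ by at most $r$. Let $\prec$ be the transitive closure of the relation ``$j<k$, and $j,k$ are dependent''. Up to isomorphism, this labelled order depends only on the trace $u$ represented by the word. The \emph{height} $\tau(u)$ is the largest number of pieces in a chain. It equals the number of cliques in the Cartier--Foata normal form of $u$, and
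\begin{equation}\label{e:subadd}
 \max\{\tau(u),\tau(v)\}\le\tau(uv)\le\tau(u)+\tau(v).
\end{equation}

Throughout, $c$ and $C$ denote positive constants that may depend on $r$ and may change from line to line. An event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-A})$ for every $A$.

\subsection{The random heap and the Brownian order}

Let $(S_t)_{t\ge0}$ be the random walk, started at $0$ unless stated otherwise, with steps
\[
 +r\ \text{ with probability }\frac1{r+1},\qquad -1\ \text{ with probability }\frac r{r+1}.
\]
The steps have mean $0$ and variance $r$. Call a time $t$ a \emph{piece} if $S_t=S_{t-1}+r$, and give it the column $S_t$. This defines an infinite heap. For a time interval $I$, let $H(I)$ be the height of the trace formed by the pieces in $I$, and put
\[
 h(n)=\esp H\bigl((0,n]\bigr).
\]

Let $B$ be a standard Brownian motion. We use the following theorem of Harrison and Shepp~\cite{HS}. For each $x\in\mathbb{R}$ and $a\ge0$, the equation
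\begin{equation}\label{e:skew}
 X_t=x+B_t-B_a+\tfrac13L_t,\qquad t\ge a,
\end{equation}
where $L$ is the symmetric local time of $X$ at $0$, has a unique strong solution. The process $|X|$ is a reflected Brownian motion, and the excursions of $X$ from $0$ are positive independently with probability $2/3$. In particular, for $t>a$, the variable $X_t$ has an everywhere positive density and $L_t$ is unbounded.

For each integer $i\ge0$, let $X^i$ be the solution with $x=0$ and $a=i$. All these processes are driven by the same $B$. For $i<j$, write $i\lhd j$ if $X^i_j>0$. Let $\kappa(N)$ be the expected largest length of a sequence $i_1\lhd i_2\lhd\cdots$ in $\{0,\dots,N-1\}$.

\begin{theorem}\label{t:exponent}
There is a number $\nu$ with $\frac12<\nu<1$ such that, for every $r\ge1$,
\[
 h(n)=n^{\nu+o(1)}\qquad\text{as }n\to\infty .
\]
It is characterized by $\kappa(N)=N^\nu(\log N)^{O(1)}$.
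\end{theorem}

\subsection{Uniform pyramids and uniform traces}

A \emph{pyramid} is a trace of $\M^{(r)}$ that has a unique minimal piece, located in column $0$.

\begin{theorem}\label{t:pyramid}
Let $r\ge1$ and $\eps>0$. With overwhelming probability, a uniform pyramid with $n$ pieces has height between $n^{\nu-\eps}$ and $n^{\nu+\eps}$.
\end{theorem}

Let $u_L$ be a uniform trace of length $L$ in $\M^{(r)}_n$. The limit
\[
 \gamma_n=\lim_{L\to\infty}\esp\tau(u_L)/L
\]
exists~\cite{KMM}. The \emph{speedup} is $\rho_n=1/\gamma_n$. By \cite[\S3.2]{AM}, it is the stationary mean size of a Cartier--Foata clique under the uniform measure on the boundary of $\M_n^{(r)}$.

\begin{theorem}\label{t:speedup}
For every $r\ge1$, the speedup of $\M_n^{(r)}$ satisfies $\rho_n=n^{2-2\nu+o(1)}$ as $n\to\infty$.
\end{theorem}

\section{Examples and applications}\label{s:examples}

\subsection{Heaps of dimers}

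Let $r=1$ and consider the word $0\,1\,2\,3\,0\,1\,2$. Its layers are $\{0\}$, $\{1\}$, $\{0,2\}$, $\{1,3\}$, $\{2\}$, so its height is $5$. The fourth piece, in column $3$, is comparable with neither the fifth nor the sixth. A chain can follow the columns as they rise, but after a fall it must give up either some high pieces before the fall or some low pieces after it. In a large heap this choice arises at every scale.

The monoid $\M_3^{(1)}$ is $\langle a,b,c\mid ab=ba\rangle$, whose speedup $5(7-\sqrt5)/22\approx1.08$ is computed in \cite{AM}. By Theorem~\ref{t:speedup}, a typical layer in $\M_n^{(1)}$ uses a fraction $n^{1-2\nu+o(1)}$ of the letters, which tends to $0$ polynomially. With the numerical value of \cite{CG}, the speedup would grow like $n^{0.37}$.

\subsection{Directed animals}

A \emph{directed animal} on the square lattice is a finite subset of $\ZZ^2$ that contains the origin, and in which every site is joined to the origin by a path of the subset with steps $(\pm1,1)$. On the triangular lattice the step $(0,2)$ is also allowed. The \emph{height} of an animal is one plus its largest second coordinate.

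We recall some classical facts \cite{Dh,GV,BP,BR}. Drop a dimer in column $i$ for each site $(i,j)$, in order of increasing $j$. This is a bijection from triangular animals with $n$ sites onto pyramids of $n$ dimers, of which there are $\binom{2n-1}{n}$. The height of the animal lies between $\tau$ and $2\tau$, where $\tau$ is the height of the pyramid. Square animals correspond, with equality of heights, to the \emph{strict} pyramids, in which no piece covers a piece of its own column. Their number $a_n$ has order $3^n/\sqrt n$. Every pyramid arises in exactly one way from a strict pyramid by replacing each piece with a nonempty stack of dimers.

\begin{corollary}\label{c:animals}
On the square lattice and on the triangular lattice, for every $\eps>0$, a uniform directed animal with $n$ sites has height between $n^{\nu-\eps}$ and $n^{\nu+\eps}$ with overwhelming probability. In particular its mean height is $n^{\nu+o(1)}$.
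\end{corollary}

\begin{proof}
The triangular case follows directly from Theorem~\ref{t:pyramid}. For the square lattice, take a uniform strict pyramid $u$ with $n$ pieces. Replace its pieces by independent stacks, of size $j\ge1$ with probability $3\cdot4^{-j}$, and call the result $u'$. A given pyramid with $n'$ pieces is obtained with probability at most
\[
 3^n4^{-n'}/a_n\le C\sqrt n\,\Big/\binom{2n'-1}{n'} .
\]
With overwhelming probability, $n\le|u'|\le2n$ and all stacks have size at most $n^\eps$. Applying Theorem~\ref{t:pyramid} to each $n'\in[n,2n]$ gives $n^{\nu-\eps}\le\tau(u')\le(2n)^{\nu+\eps}$ with overwhelming probability. Finally $\tau(u)\le\tau(u')\le n^\eps\tau(u)$, and $\eps$ is arbitrary.
\end{proof}

\section{Auxiliary tools}\label{s:tools}

\subsection{Normal words and fronts}

A word $x_1\cdots x_L$ is \emph{normal} if $x_{k+1}\le x_k+r$ for all $k<L$. The columns of the successive pieces of $S$ form a normal word.

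\begin{lemma}\label{l:normal}
\begin{enumerate}
\item In a normal word, if $j<k$ and $x_j\le x_k$, then $j\prec k$. Moreover, $j$ is joined to $k$ by an increasing sequence of pieces, each dependent on the next, with columns in $[x_j,x_k]$.
\item Every trace of $\M^{(r)}$ is represented by exactly one normal word.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1, use induction on $k-j$. If $x_k\le x_j+r$, the two pieces are dependent. Otherwise let $i$ be the first index after $j$ with $x_i>x_j$. Then $x_i\le x_{i-1}+r\le x_j+r<x_k$. So $i<k$, the pieces $j$ and $i$ are dependent, and the induction hypothesis applies to $i$ and $k$.

For 2, the lexicographically largest representative is normal, since two consecutive letters with $x_{k+1}>x_k+r$ could be exchanged. By 1, the first letter of a normal word is the largest column of a minimal piece, so it is determined by the trace. Cancel it and use induction.
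\end{proof}

Given a time $s$ and an integer $y$, the \emph{front from $(s,y)$} is the process $(Y_t)_{t\ge s}$ with $Y_s=y$ and
\[
 Y_t=\begin{cases}
 S_t&\text{if $t$ is a piece and }Y_{t-1}-r\le S_t<Y_{t-1},\\
 Y_{t-1}&\text{otherwise.}
 \end{cases}
\]
In the first case we say that the front \emph{moves}.

\begin{lemma}\label{l:front}
\begin{enumerate}
\item The front from $(s,y)$ is a nondecreasing function of $y$.
\item Let $p$ be a piece, and let $Y^p_t$ be the least column of a piece $q$ with $p\preceq q$ and $q\le t$. Then $Y^p$ is the front from $(p,S_p)$. A piece $t>p$ satisfies $p\prec t$ if and only if $S_t\ge Y^p_t$.
\item Let $Y$ be the front from $(s,y)$, and let $p\le s$ be a piece with $S_p\le y$. For every $t\ge s$ there is a piece $q\le t$ with $p\preceq q$ and $S_q\le Y_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y<y'$. If a piece in column $z$ moves a front located at $y'$, then $z\ge y-r$, so it sends a front located at $y$ to $\min(y,z)\le z$. If it does not, the order is preserved because fronts never rise. This proves 1.

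For 2, consider a piece $t>p$. If $S_t<Y^p_{t-1}-r$, it is dependent on no earlier piece $q\succeq p$, so $p\not\prec t$. Otherwise let $q\succeq p$ be an earlier piece in column $Y^p_{t-1}$. Either $t$ is dependent on $q$, or $S_t>S_q$ and Lemma~\ref{l:normal} applies. In both cases $p\prec t$. Both assertions of 2 follow.

For 3, note that $Y^p_s\le y$. By 1 and 2, $Y_t^p\le Y_t$ for all $t\ge s$.
\end{proof}

\subsection{The scaling limit of fronts}

\begin{proposition}\label{p:limit}
For each $m$, let $Y^1,\dots,Y^k$ be fronts started at stopping times $s_1,\dots,s_k$, from levels determined by the walk up to those times. Suppose that, in probability as $m\to\infty$,
\[
 s_i/m\to a_i,\qquad (S_{s_i}-Y^i_{s_i})/\sqrt{rm}\to x_i ,
\]
where $a_i$ and $x_i$ are deterministic. Then the processes
\[
 \frac{S_{\lfloor mt\rfloor}}{\sqrt{rm}},\qquad
 \frac{(S-Y^i)_{\lfloor mt\rfloor\vee s_i}}{\sqrt{rm}}\quad(1\le i\le k)
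\]
converge jointly in law, locally uniformly in $t$. The limits are $B$ and the solutions of \eqref{e:skew} with data $(a_i,x_i)$, extended by $x_i$ before time $a_i$.
\end{proposition}

\begin{proof}
Put $\sigma(z)=1$ for $z>0$ and $\sigma(z)=2$ for $z\le0$, and let $\varphi(z)=z\sigma(z)$. For a front $Y$, set
\[
 E_t=S_t-Y_t+r+1,\qquad \xi_t=\varphi(E_t).
\]
The front moves at time $t$ exactly when $E_{t-1}\le0$ and the step of $S$ would take $E$ to a value $J\in\{1,\dots,r\}$. In that case $E_t=r+1$. Checking the cases gives
\begin{equation}\label{e:euler}
 \xi_t-\xi_{t-1}=\sigma(\xi_{t-1})(S_t-S_{t-1})+(r+1-2J)\,\one\{\text{the front moves at }t\}.
\end{equation}

After a move, $E$ re-enters $(-\infty,0]$ exactly at $0$. Hence, from the second move on, the values $J$ are independent and have the law of the first positive value of $S$. This law is uniform on $\{1,\dots,r\}$. Indeed, by time reversal, the mean number of visits of $S$ to $-j$ before it becomes positive equals the mean number of weak descending ladder times at level $-j$. This number is the same for all $j\ge0$, because $S$ descends by unit steps. The value $J$ is reached by an up-step from $J-r$, so all values are equally likely.

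The corrections $r+1-2J$ are therefore bounded and, apart from the first, centered. The times between moves are independent and identically distributed with infinite mean. So there are $o(m)$ moves up to time $O(m)$, in probability. By Kolmogorov's maximal inequality, the accumulated corrections in \eqref{e:euler} are uniformly $o(\sqrt m)$ in probability.

Up to this error, each $\xi^i$ is a martingale with bounded increments. The rescaled family $(S,\xi^1,\dots,\xi^k)$ is thus tight. Any limit $(B,\zeta^1,\dots,\zeta^k)$ is a continuous martingale in its own filtration, with $B$ a Brownian motion and $dt\le d\langle\zeta^i\rangle_t\le4\,dt$ after time $a_i$. By the occupation formula, $\zeta^i$ spends zero time at $0$ after $a_i$. Since $\sigma$ is continuous elsewhere, the brackets pass to the limit:
\[
 d\langle\zeta^i,B\rangle_t=\sigma(\zeta^i_t)\,dt,\qquad d\langle\zeta^i\rangle_t=\sigma(\zeta^i_t)^2\,dt .
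\]
Consequently $d\zeta^i=\sigma(\zeta^i)\,dB$. Pathwise uniqueness holds for this equation, because $\sigma$ has bounded variation and is bounded away from $0$ (Nakao~\cite{Na}). So $\zeta^i$ is a determined function of $B$, and the joint limit is unique. Tanaka's formula shows that $\varphi^{-1}(\zeta^i)$ solves \eqref{e:skew}.
\end{proof}

Let $t_i$ be the first piece after time $im$, and let $K(m,N)$ be the largest size of a chain contained in $\{t_0,\dots,t_{N-1}\}$.

\begin{corollary}\label{c:limit}
\begin{enumerate}
\item For each $N$, $\esp K(m,N)\to\kappa(N)$ as $m\to\infty$.
\item For each $A>0$ there is $c_A>0$ with the following property. If $m$ is large and $|y|\le A\sqrt m$, the front from $(0,y)$ satisfies
\[
 \pr\bigl(Y_m\le y-A\sqrt m\bigr)\ge c_A,\qquad
 \pr\bigl(S_m\le Y_m-A\sqrt m\bigr)\ge c_A .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For 1, apply Proposition~\ref{p:limit} to the fronts $Y^{t_i}$. By Lemma~\ref{l:front}, and since $\pr(X^i_j=0)=0$, the indicators of $t_i\prec t_j$ converge jointly in law to those of $i\lhd j$.

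For 2, it suffices by compactness to consider sequences along which $y/\sqrt m$ converges. Then $(y-Y_m)/\sqrt{rm}$ converges in law to $L_1/3$, and $(S_m-Y_m)/\sqrt{rm}$ converges in law to $X_1$. The first limit is unbounded above and the second is unbounded below.
\end{proof}

\subsection{Tails of the height}

By \eqref{e:subadd}, the function $h$ is nondecreasing and $h(kn)\le k\,h(n)$. Also $h(n)\ge1/(r+1)$.

\begin{lemma}\label{l:tails}
Let $H=H((0,n])$. Uniformly in $n$,
\[
 \esp\exp\Bigl(\frac{H}{Ch(n)}\Bigr)\le e,\qquad \esp H^2\le Ch(n)^2,\qquad \pr\bigl(H\ge h(n)/2\bigr)\ge c .
\]
\end{lemma}

\begin{proof}
Let $b=\lceil e\,h(n)\rceil$, so that $\pr(H\ge b)\le1/e$. The height $H((0,t])$ increases by at most one at each step. Stop when it reaches $b$, and use \eqref{e:subadd} and the strong Markov property. By induction, $\pr(H\ge kb)\le e^{-k}$ for all $k$. This gives the first two bounds, and the third follows from the Paley--Zygmund inequality.
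\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Existence and universality of the exponent}

\begin{proposition}\label{p:renorm}
Let $N$ be large, and put $\lambda=\lceil\log^2N\rceil$ and $N'=\lambda N$. For all sufficiently large $m$, depending on $N$,
\[
 c\,\lambda^{-3}\,\kappa(N')\le\frac{h(N'm)}{h(m)}\le C\lambda^{3}\,\kappa(N') .
\]
The constants do not depend on $N$ or $m$.
\end{proposition}

\begin{proof}
Put $T=N'm$ and $M=\lfloor\sqrt{\lambda m}\rfloor$. Divide $(0,T]$ into $N$ \emph{large blocks} of length $\lambda m$, and into $N'$ \emph{small blocks} of length $m$. For two blocks or pieces, write $J\prec J'$ if every piece of $J$ precedes every piece of $J'$. Define:
\begin{itemize}
\item $V$, the largest number of large blocks met by a chain;
\item $W$, the largest length of a sequence $J_1\prec J_2\prec\cdots$ of small blocks, each containing a piece;
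\item $R=\max_{[0,T]}S-\min_{[0,T]}S$, and $K=K(m,N')$.
\end{itemize}
The height is bounded above in terms of $V$ and below in terms of $W$. The main point is that $V$ and $W$ are comparable.

\smallskip
\emph{Step 1: a good event.}
Let $x$ be a multiple of $M$ with $|x|\le N'M$, and let $s$ be an endpoint of a large block. Let $s_1$ be the first time $t\ge s$ with $|S_t-x|\le3M$, and let $s_{k+1}$ be the first such time $t\ge s_k+M^2$. The $k$-th \emph{trial} for $(x,s)$ succeeds if the front from $(s_k,x+3M)$ is at most $x-4M$ at time $s_k+M^2$. By Corollary~\ref{c:limit}, it succeeds with conditional probability at least $c$, given the walk up to $s_k$.

Let $G$ be the event that the following all hold.
\begin{enumerate}
\item[(G1)] On each small block, including its initial time, the oscillation of $S$ is at most $M/10$.
\item[(G2)] For each pair $(x,s)$ as above, one of the first $\lambda$ trials succeeds.
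\item[(G3)] Each large block has height at most $C\lambda h(\lambda m)$, and each small block has height at least $c\,h(m)/\lambda$.
\end{enumerate}
Each condition fails with probability at most $N^Ce^{-c\lambda}$. For (G1) this follows from Hoeffding's maximal inequality, and for (G2) from a union bound. The first half of (G3) follows from Lemma~\ref{l:tails}. For the second half, a small block contains $\lambda$ disjoint intervals of length $\lfloor m/\lambda\rfloor$. Independently, each has height at least $h(\lfloor m/\lambda\rfloor)/2\ge h(m)/(4\lambda)$ with probability at least $c$. Hence $\pr(G^c)\le N^{-10}$.

On $G$ every small block contains a piece. Thus $t_i$ lies in the block $(im,(i+1)m]$, and
\begin{equation}\label{e:WKV}
 W\le K\le\lambda V\qquad\text{on }G .
\end{equation}

\smallskip
\emph{Step 2: ascents contain whole blocks.}
Work on $G$. Let $p<q\le T$ be pieces with $S_q-S_p\ge jM$. We claim that there are small blocks with
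\begin{equation}\label{e:ascent}
 p\prec J_1\prec\cdots\prec J_j\prec q .
\end{equation}
Take for $J_i$ the small block containing the first time after $p$ at which $S\ge S_p+(i-\frac12)M$. By (G1), all values of $S$ on $J_i$ lie strictly between $S_p+(i-1)M$ and $S_p+iM$. These blocks are therefore distinct, and they occur in order between $p$ and $q$. Lemma~\ref{l:normal} gives \eqref{e:ascent}.

\smallskip
\emph{Step 3: comparison of $V$ and $W$.}
Still on $G$, take a chain $p_0\prec\cdots\prec p_{V-1}$ whose pieces lie in distinct large blocks. Put $q_j=p_{j(2\lambda+1)}$ for $0\le j\le\ell$, where $\ell=\lfloor(V-1)/(2\lambda+1)\rfloor$. For $j<\ell$, let $w_j$ be the largest number of small blocks in a sequence $q_j\prec J_1\prec J_2\prec\cdots\prec q_{j+1}$. Then $W\ge\sum_jw_j$. Write $\Delta_j=S_{q_{j+1}}-S_{q_j}$. By Step 2,
\begin{equation}\label{e:up}
 \Delta_j<(w_j+1)M .
\end{equation}
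We claim that
\begin{equation}\label{e:down}
 w_j=0\ \Longrightarrow\ \Delta_j\le-M .
\end{equation}

Suppose that $w_j=0$ and $\Delta_j>-M$. Consider the $2\lambda+2$ pieces of the chain from $q_j$ to $q_{j+1}$. By Step 2, none of them is higher by $M$ than an earlier one. Their columns thus lie between $S_{q_{j+1}}-M>S_{q_j}-2M$ and $S_{q_j}+M$. So they all lie within $3M$ of the multiple $x$ of $M$ nearest to $S_{q_j}$, and $|x|\le N'M$ by (G1).

Let $s$ be the end of the large block containing $q_j$. Pieces that are two places apart in the chain are at least $\lambda m\ge M^2$ apart in time. By induction, the $k$-th trial for $(x,s)$ begins no later than the $(2k-1)$-th piece of the chain after $q_j$. Hence the first $\lambda$ trials take place within $[q_j,q_{j+1}]$, and one of them succeeds. Since $S_{q_j}\le x+3M$, Lemma~\ref{l:front} provides a piece $q\le q_{j+1}$ with $q_j\preceq q$ and
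\[
 S_q\le x-4M\le S_{q_{j+1}}-M .
\]
Step 2 applied to $q$ and $q_{j+1}$ gives $w_j\ge1$, a contradiction. This proves \eqref{e:down}.

Now sum \eqref{e:up} over the indices with $w_j\ge1$, and \eqref{e:down} over the others. We get
\[
 -R\le\sum_j\Delta_j\le2MW-M\,\#\{j:w_j=0\}.
\]
At most $W$ indices have $w_j\ge1$, so $\ell\le3W+R/M$. Therefore
\begin{equation}\label{e:VW}
 V\le C\lambda\,(W+1+R/M)\qquad\text{on }G .
\end{equation}

\smallskip
\emph{Step 4: expectations.}
Let $w=\esp(W\one_G)$. With probability at least $1/3$, the maximum of $S$ on $[0,T]$ exceeds $\sqrt T/4$. Applying Step 2 to the first piece and a highest piece gives $w\ge c\sqrt N$. On the other hand, $\esp R\le C\sqrt T\le CM\sqrt N$. So \eqref{e:VW} and \eqref{e:WKV} give
\[
 \esp(V\one_G)\le C\lambda w,\qquad w\le\esp K\le C\lambda^2w .
\]
By (G3) and the definitions of $V$ and $W$,
\[
 c\,\lambda^{-1}h(m)\,W\le H\bigl((0,T]\bigr)\le C\lambda^2h(m)\,V\qquad\text{on }G .
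\]
By Lemma~\ref{l:tails} and the Cauchy--Schwarz inequality, $G^c$ contributes at most $CN^{-5}h(T)\le h(T)/2$ to $h(T)$. Hence
\[
 c\,\lambda^{-1}w\le h(T)/h(m)\le C\lambda^3w .
\]
The proposition follows, since $\esp K\to\kappa(N')$ as $m\to\infty$.
\end{proof}

Fix $N$ and apply the proposition to $m=(N')^j$ for all large $j$. Since $h$ is monotone, every limit point of $\log h(n)/\log n$ lies within
\[
 \frac{3\log\lambda+C}{\log N'}\qquad\text{of}\qquad\frac{\log\kappa(N')}{\log N'} .
\]
Letting $N\to\infty$ shows that $\log h(n)/\log n$ has a limit $\nu$, and that $\kappa(N')=(N')^\nu(\log N')^{O(1)}$. This estimate extends to all integers, because $\kappa$ is nondecreasing and consecutive values of $N'$ have bounded ratio. The function $\kappa$ does not depend on $r$, so neither does $\nu$.

To complete the proof of Theorem~\ref{t:exponent}, it remains to prove the strict inequalities. For this we may take $r=1$, so that $S$ is the simple random walk.

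\subsection{The upper bound $\nu<1$}

Divide $(0,3n]$ into three intervals $I_1,I_2,I_3$ of length $n$, with heights $H_1,H_2,H_3$. For $i\in\{1,3\}$, let $E_i$ be the event that $H_i\ge h(n)/2$ and that, on $I_i$, the walk stays within $A\sqrt n$ of its initial value. By Lemma~\ref{l:tails} and Kolmogorov's inequality, we can fix $A\ge2$ such that $\pr(E_i)\ge c$ for all $n$.

Let $Y$ be the front from $(n,\,S_n-\lceil2A\sqrt n\,\rceil)$, and let $E_2$ be the event $S_{2n}\le Y_{2n}-2A\sqrt n$. By Corollary~\ref{c:limit}, $\pr(E_2)\ge c$ for large $n$. Each $E_i$ depends only on the steps in $I_i$, so the three events are independent.

Suppose that they all occur. For a piece $p\in I_1$ we have $Y^p_n\ge Y_n$, and therefore $Y^p\ge Y$ at all later times. During $I_3$ the walk stays below $Y_{2n}-1$, so $Y$ does not move and $S<Y$. By Lemma~\ref{l:front}, no piece of $I_1$ precedes a piece of $I_3$. Every chain thus misses $I_1$ or $I_3$, and
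\[
 H\bigl((0,3n]\bigr)\le H_1+H_2+H_3-h(n)/2 .
\]
The bound $H_1+H_2+H_3$ holds in all cases. Taking expectations gives $h(3n)\le(3-c)h(n)$ for large $n$. Hence $\nu\le\log(3-c)/\log3<1$.

\subsection{The lower bound $\nu>1/2$}

Call a \emph{path} an increasing sequence of pieces in which consecutive pieces are dependent. Let $\theta_M$ be the first time at which $S=M$. Let $U(M)$ be the largest size of a path made of pieces in $(0,\theta_M]$ with columns at least $1$, and put $u(M)=\esp U(M)$.

By Lemma~\ref{l:normal}, a path can be joined to a later path that begins at least as high as it ends, using only intermediate columns. Together with the strong Markov property, this gives
\begin{equation}\label{e:super}
 u(M+M')\ge u(M)+u(M') .
\end{equation}
We also have
\begin{equation}\label{e:uh}
 u(M)\le C\,h(M^2).
\end{equation}
To see this, let $s_1=0$, and let $s_{j+1}$ be the first time $t\ge s_j+M^2$ with $S_t\ge0$. The intervals $(s_j,s_j+M^2]$ contain all pieces with positive columns. During each of them the walk reaches $M$ or above with conditional probability at least $c$. So the number of intervals that begin before $\theta_M$ has bounded mean, and Wald's identity gives \eqref{e:uh}.

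\begin{lemma}\label{l:gain}
There is $c>0$ such that $u(3M)\ge(3+c)u(M)$ whenever $M$ is a multiple of $128$.
\end{lemma}

\begin{proof}
Write $M=8k$ and $k=16a$. For $i=1,2,3$, let $U_i$ be the largest size of a path made of pieces in $(\theta_{(i-1)M},\theta_{iM}]$ with columns above $(i-1)M$. Each $U_i$ has mean $u(M)$, and $U(3M)\ge U_1+U_2+U_3$. We show that it is sometimes better to sacrifice the beginning of the third path, descend, and climb again.

After time $\theta_{2M}$, decompose the walk into its excursions from level $2M$. The sequence of signs, the sequence of downward excursions, and the sequence $f_1,f_2,\dots$ of upward excursions are independent. The variable $U_3$ is a function of $(f_i)$.

Let $Y$ be the front from $(\theta_{2M},2M)$, and let $\theta$ be the time at which it reaches $M$. The front moves only during downward excursions. So the number $Z$ of upward excursions before $\theta$ is independent of $(f_i)$.

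We first bound $Z$. When the front arrives at level $2M-j$, the walk is at that level too. The next move occurs when the walk, having reached $2M-j-2$, first returns to $2M-j-1$. By the gambler's ruin formula, the walk stays below $2M+a$ until time $\theta$ with probability
\[
 \prod_{j=0}^{M-1}\frac{a+j}{a+j+2}=\frac{a(a+1)}{(a+M)(a+M+1)}\ge129^{-2}.
\]
An upward excursion reaches height $a$ with probability $1/a$, so this probability also equals $\esp(1-1/a)^Z$. Consequently the event $E=\{Z<k\}$ satisfies
\[
 \pr(E)\ge129^{-2}-(1-1/a)^k\ge129^{-2}-e^{-16}>0 .
\]

Let $F$ be the event that $f_1,\dots,f_k$ all have height less than $k$. Then $\pr(F)=(1-1/k)^k\ge1/4$. Let $U^-$ be the largest size of a path in $f_1,\dots,f_k$. Let $U^+$ be defined like $U_3$, but from the sequence $f_{k+1},f_{k+2},\dots$. On $F$ we have $U_3\le U^-+U^+$. On $F$, too, the excursions $f_1,\dots,f_k$ end before the walk reaches $2M+k$. Using \eqref{e:super}, we get
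\[
 \esp(U^-\one_F)\le u(k)\le u(M)/8 .
\]
Finally, let $U^*$ be the largest size of a path with columns above $M$, between time $\theta$ and the next visit to $2M$. By the strong Markov property, $\esp(U^*\one_E)=\pr(E)u(M)$. The pair $(\one_E,U^*)$ is independent of $(f_i)$.

On $E\cap F$ we can join, in this order, the paths realizing $U_1$ and $U_2$, the piece $\theta_{2M}$, the pieces at which $Y$ moves up to time $\theta$, and the paths realizing $U^*$ and $U^+$. The last path comes after the others because $Z<k$. All these pieces have positive columns and occur by time $\theta_{3M}$. Therefore
\[
 U(3M)\ge U_1+U_2+U_3+(U^*-U^-)\,\one_{E\cap F}.
\]
Taking expectations gives
\[
 u(3M)\ge3u(M)+\pr(E)\Bigl(\frac14-\frac18\Bigr)u(M).\qedhere
\]
\end{proof}

By iteration, $u(128\cdot3^j)\ge(3+c)^j$. With \eqref{e:uh}, this yields $2\nu\ge\log(3+c)/\log3>1$. The proof of Theorem~\ref{t:exponent} is complete.

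\subsection{Uniform pyramids}

We prove Theorem~\ref{t:pyramid}, for general $r$. By Lemma~\ref{l:normal}, a normal word represents a pyramid if and only if $x_1=0$ and $x_k\ge\min_{j<k}x_j-r$ for all $k>1$. Cut such a word just before each new strict minimum. Up to translation, each factor is a \emph{half-pyramid}, that is, a normal word that starts with $0$ and has no negative letter. Each factor starts lower than the previous one, by a shift in $\{1,\dots,r\}$. Conversely, every finite sequence of half-pyramids and shifts gives a pyramid.

Half-pyramids with $k\ge1$ pieces correspond to trajectories of the walk from $-r$ to $-r$ that have $k$ up-steps and never go below $-r$. There are $\frac1{rk+1}\binom{(r+1)k}{k}$ such trajectories, and each has probability $z^k$, where $z=r^r/(r+1)^{r+1}$. The walk started at $-r$ eventually steps to $-r-1$. Hence the total weight of these trajectories, including the empty one, is $(r+1)/r$. It follows that
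\[
 \pr(Q=q)=r\,z^{|q|}
\]
defines a random half-pyramid $Q$. By Stirling's formula, $\pr(|Q|=k)$ has order $k^{-3/2}$.

Take independent copies $Q_1,Q_2,\dots$, with sizes $k_1,k_2,\dots$, and independent uniform shifts. A given pyramid with $n$ pieces is formed by an initial segment of this sequence with probability $rz^n$. So we obtain a uniform pyramid by conditioning on the event
\[
 \{k_1+\cdots+k_j=n\text{ for some }j\}.
\]
This event has probability at least $\pr(k_1=n)\ge cn^{-3/2}$. Conditioning on it therefore preserves overwhelming probability.

Fix a small $\eps>0$, and let $N_j(l)=\#\{i\le j:k_i\ge l\}$. The following hold with overwhelming probability.
\begin{enumerate}
\item[(a)] For all $i\le n$ with $k_i\le n$, we have $\tau(Q_i)\le n^\eps k_i^\nu$. If also $k_i\ge n^{1-4\eps}$, then $\tau(Q_i)\ge n^{\nu-6\eps}$.
\item[(b)] For all $j\le n$ and $1\le l\le2n$, we have $c\,jl^{-1/2}-n^\eps\le N_j(l)\le Cjl^{-1/2}+n^\eps$.
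\end{enumerate}
Statement (b) follows from Chernoff's bounds. For (a), observe that for every set $D$ of integers,
\[
 \pr\bigl(|Q|=k,\ \tau(Q)\in D\bigr)\le r\,\pr\bigl(H((0,(r+1)k])\in D\bigr).
\]
The upper bound in (a) then follows from Theorem~\ref{t:exponent} and Lemma~\ref{l:tails}. For the lower bound, the interval $(0,(r+1)k]$ contains $\lfloor n^\eps\rfloor$ disjoint intervals of length $\lceil n^{1-5\eps}\rceil$. Independently, each has height at least $n^{\nu-6\eps}$ with probability at least $c$.

Assume (a) and (b), and suppose that $k_1+\cdots+k_j=n$. Since $N_j(2n)=0$, we have $j\le Cn^{1/2+\eps}$. By \eqref{e:subadd}, summing over powers of two $l\le n$ and using $\nu>1/2$, the height of the pyramid is at most
\[
 n^\eps\sum_{i\le j}k_i^\nu\le n^\eps\sum_l(2l)^\nu\bigl(Cjl^{-1/2}+n^\eps\bigr)\le Cn^{\nu+2\eps}.
\]
Next let $l_0=\lceil n^{1-4\eps}\rceil$, and suppose that $k_i<l_0$ for all $i\le j$. Then (b) gives $j\le Cn^\eps l_0^{1/2}$. Summing over powers of two $l\le l_0$, we get
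\[
 n\le\sum_l2l\bigl(Cjl^{-1/2}+n^\eps\bigr)\le Cn^\eps l_0 ,
\]
which is false for large $n$. So some $Q_i$ with $i\le j$ has at least $l_0$ pieces. By (a) and \eqref{e:subadd}, the pyramid has height at least $n^{\nu-6\eps}$. Since $\eps$ is arbitrary, Theorem~\ref{t:pyramid} follows.

\subsection{The speedup}

We prove Theorem~\ref{t:speedup}. Fix a large $n$ and start the walk at level $n$. Put $T=(r+1)L+n+r-1$, and let $F$ be the event that $S$ stays in $[1-r,n]$ up to time $T$ and that $S_T=1-r$.

Every trajectory in $F$ has exactly $L$ pieces, so they all have the same probability. Reading the columns of the pieces is a bijection from these trajectories onto the normal words of length $L$ in the letters $1,\dots,n$. By Lemma~\ref{l:normal}, the heap conditioned on $F$ is a uniform trace of length $L$ in $\M_n^{(r)}$. We claim that, for large $L$,
\begin{equation}\label{e:strip}
 \pr(F)\ge c_n\,e^{-CT/n^2},
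\end{equation}
where $c_n>0$ does not depend on $L$. By Donsker's theorem, from any point of $[n/3,2n/3]$, the walk stays in $[1,n]$ for $n^2$ steps and ends in $[n/3,2n/3]$ with probability at least $c$. Descend from $n$ to this interval, and repeat such periods until the remaining time lies between $2n$ and $2n+n^2$. Finish with loops of one up-step and $r$ down-steps, followed by a descent to $1-r$. The number of remaining steps has the required residue modulo $r+1$, by the definition of $T$. This proves \eqref{e:strip}.

\smallskip
\emph{Upper bound on $\gamma_n$.}
Cover $(0,T]$ by $b=\lceil T/n^2\rceil$ intervals of length $n^2$. Their heights $H_1,\dots,H_b$ are independent under $\pr$. By Jensen's inequality and Lemma~\ref{l:tails},
\[
 \frac{\esp\bigl(\sum_iH_i\mid F\bigr)}{Ch(n^2)}
 \le\log\esp\Bigl(\exp\frac{\sum_iH_i}{Ch(n^2)}\Bigm|F\Bigr)\le b+\log\frac1{\pr(F)} .
\]
Divide by $L$ and use \eqref{e:strip}. This gives $\gamma_n\le Ch(n^2)/n^2=n^{2\nu-2+o(1)}$.

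\smallskip
\emph{Lower bound on $\gamma_n$.}
Fix $\eps\in(0,1)$ and put $M=\lfloor n^{1-\eps}\rfloor$. Take $b=\lfloor T/(3M^2)\rfloor$ consecutive blocks of length $3M^2$ in $(0,T]$. A block that starts at time $s$ and level $y$ is \emph{good} if the following happen in succession.
\begin{enumerate}
\item Within $M^2$ steps, the front from $(s,y+M)$ reaches a level at most $y-2M$.
\item Within $M^2$ further steps, the walk reaches a level at least $y-M$.
\item On the interval $J$ formed by the next $\lfloor\delta M^2\rfloor$ steps, the walk stays within $M/2$ of its initial value, and $H(J)\ge h(|J|)/2$.
\end{enumerate}
Here $\delta>0$ is a small constant. The first stage has probability at least $c$ by Corollary~\ref{c:limit}. At its end the walk is within $r$ of $y-2M$, so the second stage also has conditional probability at least $c$. So does the third, by Lemma~\ref{l:tails} and Kolmogorov's inequality, if $\delta$ is small enough.

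Goodness depends only on the steps in the block. Hence, for suitable constants, the probability that fewer than $cb$ blocks are good is at most $e^{-c'b}$. For large $n$, \eqref{e:strip} shows that this is $o(\pr(F))$ as $L\to\infty$. Conditionally on $F$, there are thus at least $cb$ good blocks with probability tending to one.

In a good block, the columns of the pieces of $J$ lie in $[y-2M,y]$. By Lemmas~\ref{l:front} and~\ref{l:normal}, every piece $p\le s$ with $S_p\le y+M$ precedes all of them. Therefore, if two good blocks have starting levels within $M$ of each other, the interval $J$ of the earlier block precedes that of the later one.

On $F$ all starting levels lie in $[1-r,n]$. By the pigeonhole principle, at least $cbM/n$ good blocks start in one interval of length $M$. Joining the longest chains of their intervals $J$ gives
\[
 \gamma_n\ge c\,\frac{h(M^2)}{Mn}=n^{(1-\eps)(2\nu-1)-1+o(1)} .
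\]
Letting $\eps\to0$ gives $\gamma_n\ge n^{2\nu-2+o(1)}$. Since $\rho_n=1/\gamma_n$, Theorem~\ref{t:speedup} follows.

\section{Conclusion and perspectives}\label{s:conclusion}

A single exponent $\nu\in(1/2,1)$ governs the height of planar directed animals, the height of pyramids of segments of any length, and the speedup of a line of actions under the uniform measure. The models share this exponent because their orders have the same continuous limit.

The main open problem is the value of $\nu$. The relation $\kappa(N)=N^\nu(\log N)^{O(1)}$ reduces it to a question about equation~\eqref{e:skew}, with no lattice involved. It is also natural to ask whether the height divided by its mean converges in law. Such a limit should define a directed distance on the Brownian order.

Our proofs use the linear order of the alphabet through Lemma~\ref{l:normal}. When the dependence graph is a box of $\ZZ^d$ with $d\ge2$, there is no such coding by a one-dimensional walk, and the corresponding exponents will require another approach.

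\end{document}
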